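# Simply connected rigid surfaces of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are infinitely many simply connected projective surfaces $Y$ with $K_Y$ ample and $H^1(Y,T_Y)=0$. In particular, an infinitesimally rigid surface of general type need not be a $K(\pi,1)$, which answers a question of Bauer and Catanese. The examples are Hilbert modular surfaces for $\mathbb Q(\sqrt5)$. More generally, for every real quadratic field, every Hilbert modular surface of principal level of norm at least $1106$ is a simply connected rigid minimal surface of general type. We determine its Kuranishi space.

## 1. Introduction

A compact complex manifold $Y$ is *rigid* if its Kuranishi space $\operatorname{Def}(Y)$ has dimension zero. It is *infinitesimally rigid* if $H^1(Y,T_Y)=0$.

### Previous results

Bauer and Catanese [BC] proved that a rigid projective surface is either a del Pezzo surface of degree at least $5$ or a minimal surface of general type. They observed that the classical examples of general type all have contractible universal cover. These are ball quotients, irreducible bidisc quotients, Beauville surfaces, Mostow–Siu surfaces and certain Kodaira fibrations. They asked [BC, Question 1.5]:

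* **(A)** Does there exist an infinitesimally rigid surface of general type which is not a $K(\pi,1)$?
* **(B)** Does there exist a rigid, but not infinitesimally rigid, surface of general type?

Bauer and Pignatelli [BP] answered (B), and Böhning, von Bothmer and Pignatelli [BBP] gave an example with $K$ ample. Stover and Urzúa [SU] constructed infinitesimally rigid surfaces with $b_1=4$ and Chern slope tending to $3$.

The closest result to (A) is due to Frapporti and Gleissner [FG]. They answered its analogue in every dimension at least $3$, and recorded that it remains open for surfaces. They also noted that the surfaces of [BP] are not $K(\pi,1)$'s. Those surfaces have $h^1(T)=6$ and infinite fundamental group. To our knowledge, no simply connected rigid surface of general type was known.

### New results

Let $F$ be a real quadratic field with ring of integers $\mathcal O$. For a nonzero ideal $\mathfrak n$ of norm $N(\mathfrak n)$, put
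$$\Gamma(\mathfrak n)=\ker\big(\mathrm{SL}_2(\mathcal O)\to \mathrm{SL}_2(\mathcal O/\mathfrak n)\big).$$
Let $\mathbb H$ be the upper half-plane. Let $Y(\mathfrak n)$ be the minimal resolution of the Baily–Borel compactification of $\Gamma(\mathfrak n)\backslash\mathbb H^2$.

**Theorem A.** *Let $F=\mathbb Q(\sqrt5)$ and $N(\mathfrak n)\ge222$. Then $Y=Y(\mathfrak n)$ is simply connected, $K_Y$ is ample, and $H^1(Y,T_Y)=0$. With $d=\frac12|\mathrm{SL}_2(\mathcal O/\mathfrak n)|$, its invariants are*
$$\chi(\mathcal O_Y)=\frac d{60},\qquad K_Y^2=\frac{2d}{15}-\frac d{N(\mathfrak n)}.$$

This answers (A), with infinitely many homotopy types. For example, $\mathfrak n=(15)$ gives $\chi=90000$ and $K^2=696000$.

**Theorem B.** *Let $F$ be any real quadratic field and $N(\mathfrak n)\ge1106$. Then $Y=Y(\mathfrak n)$ is a simply connected rigid minimal surface of general type. Its canonical model $Z$ has only singularities of type $A$, and $\operatorname{Ext}^1(\Omega^1_Z,\mathcal O_Z)=0$. If the singularities are $A_{m_1-1},\dots,A_{m_s-1}$, then*
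$$\operatorname{Def}(Y)\cong\prod_{i=1}^s\operatorname{Spec}\ \mathbb C[t_1,\dots,t_{m_i}]/(e_1,\dots,e_{m_i}),$$
*where the $e_k$ are the elementary symmetric polynomials. Arbitrarily large $m_i$ occur.*

Thus (B) also has simply connected solutions. The bound $1106$ does not depend on $F$.

**Corollary C.**

1. *Every finite subgroup of $\mathrm{SL}_2(\mathbb C)^r$, for any $r$, is the fundamental group of an infinitesimally rigid surface with $K$ ample. This includes every finite abelian group.*
2. *Every finite group is the fundamental group of an infinitesimally rigid projective manifold with $K$ ample.*
3. *Infinitely many closed simply connected $4$-manifolds carry an Einstein metric of negative scalar curvature with no infinitesimal Einstein deformations.*

### Method

We start from the idea of Hulek and Sankaran [HS], which builds on Knöller [Kn]. The fundamental group of a compactified modular variety is a quotient of the arithmetic group. Loops around the boundary kill the unipotent elements, and a congruence subgroup argument then kills everything. Section 3 applies this to $Y(\mathfrak n)$. Simple connectivity by itself is not claimed as new; compare [vdG, Ch. IV].

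The new point is that rigidity can survive this collapse of the fundamental group. The pair (surface, boundary) is rigid by a vanishing theorem of Matsushima–Shimura type [MS]. Logarithmic rigidity is used similarly for ball quotients in [SU]. The difficulty is to exclude deformations in which boundary curves disappear.

By Serre duality, this amounts to constructing cusp forms of weights $(4,2)$ and $(2,4)$ with prescribed small Fourier coefficients at all cusps simultaneously. We construct them by comparing one explicit Rayleigh quotient with the spectral gap of Blomer and Brumley [BB]. Fourier series were used earlier for the local deformation theory of cusp singularities; see [Na] and the references there.

## 2. The surfaces

Standard facts in this section can be found in [Hi] and [vdG, Ch. I, II, IV]. We assume $N(\mathfrak n)\ge222$ and write $\Gamma=\Gamma(\mathfrak n)$ and $X=\Gamma\backslash\mathbb H^2$. Let $\pi:Y\to X^*$ be the minimal resolution of the Baily–Borel compactification, and let $D=Y\setminus X$.

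The real embeddings of $F$ are $\xi\mapsto\xi^{(1)},\xi^{(2)}$. The coordinates on $\mathbb H^2$ are $z_j=x_j+iy_j$. We put $\langle\mu,z\rangle=\mu^{(1)}z_1+\mu^{(2)}z_2$, which on $F\times F$ is the trace form. A subscript $+$ denotes totally positive elements.

The group $\Gamma$ is torsion-free. Indeed, for $\gamma\in\Gamma$ we have $2-\operatorname{tr}\gamma=\det(\gamma-1)\in\mathfrak n^2$. If $\gamma$ has finite order, this element has norm at most $16$ in absolute value. So it vanishes, and $\gamma=1$. Hence $X$ is smooth and $\pi_1(X)=\Gamma$.

### Cusps

For $\kappa=(\alpha:\beta)\in\mathbb P^1(F)$, put $\mathfrak a=\alpha\mathcal O+\beta\mathcal O$. Choose $g\in\mathrm{SL}_2(F)$ with first column $(\alpha,\beta)^t$ and second column in $\mathfrak a^{-1}$. Near $\kappa$ we use $g^{-1}z$ as coordinate, and again call it $z$. The stabiliser of $\kappa$ in $\Gamma$ is then the group $M\rtimes V$ of maps $z\mapsto\eta z+b$, where
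$$b\in M=\mathfrak n\mathfrak a^{-2},\qquad \eta\in V=\{\varepsilon^2:\varepsilon\in\mathcal O^\times,\ \varepsilon\equiv1 \bmod\mathfrak n\}\cong\mathbb Z .$$
Every nonzero $b\in M$ satisfies $|N(b)|\ge N(M)$. Put
$$h=N(\mathfrak a)^{-2}=\frac{N(M)}{N(\mathfrak n)},\qquad W_\kappa=\{y_1y_2>h\}.$$

The horoballs $W_\kappa$ are pairwise disjoint. In the original coordinates, $W_\kappa$ is given by
$$N(\mathfrak a)^2\prod_j \frac{y_j}{|\beta^{(j)}z_j-\alpha^{(j)}|^{2}}>1 .$$
For a second cusp $(\alpha':\beta')$, in each factor we have $|\beta z-\alpha|\,|\beta'z-\alpha'|\ge y\,|\alpha\beta'-\alpha'\beta|$. Since $\alpha\beta'-\alpha'\beta$ is a nonzero element of $\mathfrak a\mathfrak a'$, the product of the two left-hand sides is at most $1$.

Consequently the sets $(M\rtimes V)\backslash W_\kappa$, one for each cusp of $X^*$, are disjoint punctured neighbourhoods of the cusps.

### Resolution

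Let $A_k$ ($k\in\mathbb Z$) be the consecutive lattice points on the boundary of the convex hull of $M_+$ in $\mathbb R^2$. Each pair $A_k,A_{k+1}$ is a basis of $M$. We have $A_{k-1}+A_{k+1}=b_kA_k$ with $b_k\ge2$, and not all $b_k$ equal $2$.

The cones spanned by these pairs define a toric partial compactification of $M\backslash W_\kappa$. Its charts $(u,v)$ are given by
$$2\pi i\,z=A_k\log u+A_{k+1}\log v. \tag{1}$$
The group $V$ acts freely on it, and the quotient is a neighbourhood in $Y$ of a cycle of rational curves $D_k$. One has
$$K_Y\cdot D_k=-D\cdot D_k=b_k-2.$$

Let $M^\vee$ be the dual of $M$ for the trace form. For $\mu\in M^\vee$ put
$$q^\mu=e^{2\pi i\langle\mu,z\rangle}=u^{\langle\mu,A_k\rangle}v^{\langle\mu,A_{k+1}\rangle}.$$
By (1), the forms $dz_1,dz_2$ are a local frame of $\Omega^1_Y(\log D)$, and $\omega=dz_1\wedge dz_2$ is a local frame of $K_Y+D$. Hence
$$\Omega^1_Y(\log D)=L_1\oplus L_2,$$
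where $L_j$ is generated by $dz_j$. Near $D$ the transition functions of $L_j$ are constant, so $L_j\cdot D_k=0$.

## 3. Simple connectivity

**Proposition 3.1.** *$Y$ is simply connected.*

*Proof.* We follow the scheme of [HS]. The map $\psi:\Gamma=\pi_1(X)\to\pi_1(Y)$ is surjective because $Y$ is smooth.

A unipotent element of $\Gamma$ is a translation by some $b\in M$ at some cusp. By (1), it is represented up to conjugacy by a loop in $\{0<|u|,|v|<\delta\}$, with $\delta$ small. This loop contracts in the full bidisc. So $\ker\psi$ contains the subgroup $U$ generated by the unipotent elements of $\Gamma$.

The group $U$ is normal in the larger group $\mathrm{SL}_2(\mathcal O)$. Serre [Se, Théorème 2 and its corollaries] proved two facts for real quadratic $F$. The normal closure in $\mathrm{SL}_2(\mathcal O)$ of the elementary matrices of level $\mathfrak n$ has finite index, and every subgroup of finite index is a congruence subgroup. Hence $U\supset\Gamma(\mathfrak m)$ for some nonzero $\mathfrak m\subset\mathfrak n$.

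It remains to work modulo $\mathfrak m$. By the Chinese remainder theorem, we may work in one local factor $R$ of $\mathcal O/\mathfrak m$. The image of $U$ contains
$$\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \begin{pmatrix}1&0\\x&1\end{pmatrix},\quad \begin{pmatrix}1+x&-x\\x&1-x\end{pmatrix}\qquad(x\in\mathfrak nR).$$
If $\mathfrak nR=R$, the first two types generate $\mathrm{SL}_2(R)$. Otherwise, multiplication by the first two types reduces any matrix of level $\mathfrak nR$ with upper left entry $a$ to $\operatorname{diag}(a,a^{-1})$. The third type realises every such $a$. Thus $U=\Gamma$. ∎

## 4. The canonical model

The proof of the next proposition uses the horoball method of Bakker and Tsimerman [BT].

**Proposition 4.1.** *$K_Y$ is nef and big. The only irreducible curves $C$ with $K_Y\cdot C=0$ are the $D_k$ with $b_k=2$.*

*Proof.* The class $L=K_Y+D$ is the pullback of an ample class on $X^*$. So it is nef and big, and positive on every irreducible curve not contained in $D$. Since $2K_Y=L+(L-2D)$, it suffices to show that $L-2D$ is nef. Its degree on $D_k$ is $2(b_k-2)\ge0$.

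Give $L|_X$ the invariant metric $|\omega|=y_1y_2$. In each horoball put $s=\sqrt{y_1y_2/2h}$, and replace this metric by the one with
$$-\log|\omega|=-\log(2h)+2f(s),\qquad f(s)=\begin{cases}-\log s,&s\le1,\\ 1-s,&s\ge1.\end{cases}$$
The metric is unchanged where $s\le1$. The function $f$ is convex and decreasing, and $s$ is concave in $y$. So $f(s)$ is convex in $y$, and therefore plurisubharmonic. Thus the new metric has semipositive curvature current on $X$.

Let $C\not\subset D$ be an irreducible curve. Consider a branch of $C$ at a point of $D$, with parameter $\tau$. Suppose that $u,v$ in (1) vanish on it to orders $a,b\ge0$. The branch contributes $a+b$ to $D\cdot C$. With $A=aA_k+bA_{k+1}$, we have $y_j=-\frac{A^{(j)}}{2\pi}\log|\tau|+O(1)$. Hence
$$-\log|\omega|=c\log|\tau|+O(1),\qquad c=\frac1\pi\sqrt{\frac{N(A)}{2h}} .$$
The geometric mean is superadditive, so $\sqrt{N(A)}\ge(a+b)\sqrt{N(M)}$. Therefore
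$$c\ge\frac{a+b}{\pi}\sqrt{N(\mathfrak n)/2}\ \ge\ 2(a+b).$$
On the normalisation of $C$, the curvature is a positive measure of total mass $L\cdot C$, with an atom of mass $c$ at this branch. Summing over the branches gives $L\cdot C\ge2D\cdot C$. ∎

Thus $Y$ is minimal of general type. The map $\rho:Y\to Z$ to its canonical model contracts exactly the chains of boundary curves with $b_k=2$.

## 5. Vanishing and interpolation

Put $E_j=L_j\otimes K_Y$ and
$$E=E_1\oplus E_2=\Omega^1_Y(\log D)\otimes K_Y.$$
A section of $E_1$ over $X$ has the form $f\,dz_1\otimes\omega$, where $f$ transforms with weight $(4,2)$. We give the arguments for $E_1$. Those for $E_2$ follow by exchanging the two factors.

### 5.1. The spectral input

Let $\Delta_j$ be the Casimir operator of the $j$th factor of $G=\mathrm{SL}_2(\mathbb R)^2$. We normalise it to act in weight zero as $-y_j^2(\partial_{x_j}^2+\partial_{y_j}^2)$. Put
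$$\lambda_0=\tfrac14-\left(\tfrac7{64}\right)^2>0.238 .$$
We use the following known result.

**Spectral gap.** *The orthogonal complement of the constants in $L^2(\Gamma\backslash G)$ is a direct integral of irreducible unitary representations $\pi_1\otimes\pi_2$. Each $\pi_j$ is either tempered, or a complementary series with Casimir eigenvalue at least $\lambda_0$.*

Indeed, $\Gamma$ is a congruence subgroup, so the residual spectrum consists of the constants and the continuous spectrum is tempered. Every cuspidal representation of $\mathrm{SL}_2$ occurs in the restriction of one of $\mathrm{GL}_2$ [LL]. For the latter, the bound $7/64$ towards the Ramanujan conjecture holds at every place [BB, Theorem 1].

By the classification of the unitary dual of $\mathrm{SL}_2(\mathbb R)$, if such a $\pi_j$ has a vector of weight $k$, its Casimir eigenvalue lies in
$$[\lambda_0,\infty)\ \ (k=0),\qquad \{0\}\cup[\lambda_0,\infty)\ \ (k=2),\qquad \{-2,0\}\cup[\lambda_0,\infty)\ \ (k=4). \tag{2}$$

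Let $\mathcal H_{k_1,k_2}$ be the Hilbert space of functions of weight $(k_1,k_2)$ with norm
$$\|f\|^2=\int_X|f|^2\,y_1^{k_1-2}y_2^{k_2-2}\,dx\,dy .$$
The $L^2$ Dolbeault complex of $E_1|_X$ is
$$\mathcal H_{4,2}\longrightarrow\mathcal H_{2,2}\oplus\mathcal H_{4,0}\longrightarrow\mathcal H_{2,0}.$$
Its differentials are formed from the lowering operators $\Lambda_j=2y_j^2\,\partial/\partial\bar z_j$. In particular, we normalise $\|\bar\partial f\|^2=\|\Lambda_1f\|^2+\|\Lambda_2f\|^2$.

**Lemma 5.1.**

(a) *If $f$ and $\bar\partial f$ are in $L^2$, and $f$ is orthogonal to all holomorphic elements of $\mathcal H_{4,2}$, then $\|\bar\partial f\|^2\ge\lambda_0\|f\|^2$.*

(b) *Every smooth, compactly supported, $\bar\partial$-closed $E_1$-valued $(0,1)$-form on $X$ equals $\bar\partial f$ for some smooth $f\in\mathcal H_{4,2}$.*

*Proof.* For the lowering operator from weight $k$ to weight $k-2$, both $\Lambda_j^*\Lambda_j$ and $\Lambda_j\Lambda_j^*$ equal $\Delta_j+\frac k2(\frac k2-1)$. Operators belonging to different factors commute. So the Dolbeault Laplacian is
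$$\square=\Delta_1+\Delta_2+2$$
in every degree.

The metric on $X$ is complete. Hence $\square$ is essentially self-adjoint, and its form domain in degree zero consists of all $f\in L^2$ with $\bar\partial f\in L^2$.

The constants do not contribute to any of these weights. By (2), the spectrum of $\square$ lies in

* $\{0\}\cup[\lambda_0,\infty)$ on $\mathcal H_{4,2}$,
* $[2,\infty)$ on $\mathcal H_{2,2}$,
* $[\lambda_0,\infty)$ on $\mathcal H_{4,0}$.

The first statement gives (a). The other two show that $\square$ is invertible in degree one. For a form $\alpha$ as in (b), take $f=\bar\partial^*\square^{-1}\alpha$. It is smooth by elliptic regularity. ∎

### 5.2. Vanishing

**Lemma 5.2.** *A holomorphic $L^2$ section of $E_1$ on a punctured neighbourhood of a cusp has a Fourier expansion $f=\sum_{\mu\in M^\vee_+}a_\mu q^\mu$. It extends across $D$ as a holomorphic section of $E_1$.*

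*Proof.* Expand $f=\sum_{\mu\in M^\vee}a_\mu q^\mu$ on $\{y_1y_2>c\}$, for $c$ large. Invariance under $V$ gives $a_{\eta\mu}=\eta^{(1)}a_\mu$. In particular $a_0=0$. By Parseval's identity and unfolding, the squared norm of $f$ on this neighbourhood is
$$\operatorname{vol}(\mathbb R^2/M)\sum_{\mu\in V\backslash(M^\vee\setminus0)}|a_\mu|^2\int_{y_1y_2>c}e^{-4\pi\langle\mu,y\rangle}y_1^2\,dy .$$
The integral diverges unless $\mu$ is totally positive. For totally positive $\mu$, all the integers $\langle\mu,A_k\rangle$ are at least $1$. So in each chart (1), $f$ is a power series divisible by $uv$. Since $\omega$ is a constant multiple of $du\wedge dv/uv$, the section extends. ∎

**Proposition 5.3.** $H^1(Y,E)=0$.

*Proof.* The morphism $\pi$ is birational, and $L_1$ has degree zero on its exceptional curves. Relative Kawamata–Viehweg vanishing gives $R^1\pi_*E_1=0$.

A Dolbeault representative of a class in $H^1(Y,E_1)$ is therefore exact near $D$. Using a cutoff function, we may choose a representative $\alpha$ with compact support in $X$. By Lemma 5.1(b), $\alpha=\bar\partial f$ with $f$ smooth and $L^2$. Near the cusps $f$ is holomorphic, so it extends to $Y$ by Lemma 5.2. Hence the class is zero. ∎

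### 5.3. Interpolation

Put $\Theta=\mathbb C\,dz_1\oplus\mathbb C\,dz_2$. By (1), a section $s\in H^0(Y,E)$ has at each cusp $\kappa$ an expansion
$$s=\sum_{\mu\in M^\vee_+}q^\mu\,c_{\kappa,\mu}(s)\otimes\omega,\qquad c_{\kappa,\mu}(s)\in\Theta .$$
Call $\mu\in M^\vee_+$ *small* if
$$112\,\pi^2\,N(\mu)\,N(M)<N(\mathfrak n). \tag{3}$$

**Proposition 5.4.** *At each cusp $\kappa$ of $X^*$, choose finitely many small exponents $\mu$ in distinct $V$-orbits. Then the coefficients $c_{\kappa,\mu}(s)\in\Theta$ of a section $s\in H^0(Y,E)$ can be prescribed arbitrarily and simultaneously.*

*Proof.* By Lemma 5.2 and symmetry, it suffices to show that the chosen coefficient functionals $a_{\kappa,\mu}$ are linearly independent on the holomorphic part of $\mathcal H_{4,2}$.

*Test sections.* For each chosen pair $(\kappa,\mu)$, put
$$t_j=4\pi\mu^{(j)}y_j,\qquad w=t_1t_2,\qquad \xi(w)=\max\Big(0,\,1-\frac1{7w}\Big).$$
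On $W_\kappa$ define
$$\varphi_{\kappa,\mu}=\xi(w)\sum_{\eta\in V}\eta^{(1)}q^{\eta\mu}.$$
The series converges locally uniformly and has weight $(4,2)$ under $M\rtimes V$. The support lies in
$$y_1y_2\ge \frac1{112\pi^2N(\mu)},$$
and this bound exceeds $h$ by (3). So $\varphi_{\kappa,\mu}$ extends by zero to a locally Lipschitz section on $X$.

*The Rayleigh quotient.* The series is holomorphic, and $|2y_j\,\partial\xi/\partial\bar z_j|=w\xi'(w)$ for $j=1,2$. Parseval's identity and unfolding show that $\varphi=\varphi_{\kappa,\mu}$ and $\bar\partial\varphi$ are in $L^2$, with
$$\frac{\|\bar\partial\varphi\|^2}{\|\varphi\|^2}=\frac{2\int (w\xi'(w))^2\,dP}{\int\xi(w)^2\,dP},\qquad dP=\tfrac12\,t_1^2e^{-t_1-t_2}\,dt_1dt_2 .$$
Here $P$ is a probability measure on $\mathbb R_{>0}^2$. Under $P$, the variable $w$ has density
$$p(w)=\tfrac12\int_0^\infty t\,e^{-t-w/t}\,dt\le\tfrac12 .$$
The numerator is therefore at most $\int_{1/7}^\infty(7w)^{-2}dw=\frac17$.

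Since $\xi^2$ is nondecreasing and $p$ is a probability density bounded by $\frac12$, the denominator is at least
$$\frac12\int_0^2\xi(w)^2\,dw=1-\frac{\log14}7-\frac1{196}>0.61 .$$
As $1/(7\cdot0.61)<0.235$, we obtain
$$\|\bar\partial\varphi\|^2<0.235\,\|\varphi\|^2<\lambda_0\|\varphi\|^2. \tag{4}$$

*Independence.* Test sections at different cusps have disjoint supports. At the same cusp they involve disjoint sets of Fourier modes. So the $\varphi_{\kappa,\mu}$ are mutually orthogonal, and so are the $\bar\partial\varphi_{\kappa,\mu}$. Hence (4) holds for every nontrivial linear combination of them.

For holomorphic $f\in\mathcal H_{4,2}$, unfolding gives
$$(f,\varphi_{\kappa,\mu})=a_{\kappa,\mu}(f)\cdot\operatorname{vol}(\mathbb R^2/M)\int_{\mathbb R^2_{>0}}\xi(w)\,e^{-4\pi\langle\mu,y\rangle}y_1^2\,dy .$$
The last integral is finite and positive. A linear relation among the $a_{\kappa,\mu}$ would thus give a nontrivial combination of test sections orthogonal to every holomorphic $f$. By (4), this contradicts Lemma 5.1(a). ∎

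## 6. Rigidity of the canonical model

**Proposition 6.1.** *Under the hypotheses of Theorem A or of Theorem B, $\operatorname{Ext}^1(\Omega^1_Z,\mathcal O_Z)=0$.*

Here $\Omega_Z^1$ is the sheaf of Kähler differentials. The surface $Z$ is projective and Gorenstein. By Serre duality, we must show that
$$H^1(Z,\Omega^1_Z\otimes K_Z)=0. \tag{5}$$

### 6.1. The relevant exponents are small

Fix a cusp. Let $B_i$ ($i\in\mathbb Z$) be the consecutive vertices of the convex hull of $M_+$. These are the $A_k$ with $b_k\ge3$. Let $m_i$ be the lattice length of the edge $[B_i,B_{i+1}]$.

Near this cusp, $Z$ is the quotient by $V$ of the toric partial compactification defined by the cones over these edges. Write $C_i\cong\mathbb P^1$ for the toric curve belonging to $B_i$, and put $p_i=C_i\cap C_{i+1}$.

The edge $[B_i,B_{i+1}]$ contains a basis of $M$. So there is a unique $\nu_i\in M^\vee$ equal to $1$ on it. By convexity, $\nu_i\ge1$ on $M_+$, so $\nu_i$ is totally positive. Put
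$$P_i=\{\mu\in M^\vee:\ \langle\mu,B_i\rangle=1,\ \langle\mu,B_{i-1}\rangle\ge1,\ \langle\mu,B_{i+1}\rangle\ge1\}.$$
This is the set of lattice points on the segment $[\nu_{i-1},\nu_i]$. It therefore also equals $\{\mu\in M^\vee_+:\langle\mu,B_i\rangle=1\}$. Define
$$S'=\bigcup_iP_i,\qquad S''=\{\,l\nu_i:\ i\in\mathbb Z,\ 2\le l\le m_i\,\}.$$
Each set is a finite union of free $V$-orbits. The elements of $S'$ are primitive and those of $S''$ are not, so the two sets are disjoint. An element $l\nu_i\in S''$ determines both $l$ and $i$.

**Lemma 6.2.** *Under either set of hypotheses, all elements of $S'\cup S''$ are small.*

*Proof.* For $\mu\in P_i$, the inequality of arithmetic and geometric means gives
$$N(\mu)N(M)\le N(\mu)N(B_i)\le\tfrac14 .$$

For $S''$, write $B_{i+1}-B_i=m_ib$ with $b\in M$. The elements $\nu_iB_i$ and $\nu_iB_{i+1}$ are totally positive of trace $1$, so their real embeddings lie in $(0,1)$. Both embeddings of their difference $m_i\nu_ib$ therefore have absolute value less than $1$. For $l\le m_i$, it follows that
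$$N(l\nu_i)N(M)\le|N(m_i\nu_ib)|<1 .$$
Since $112\pi^2<1106$, this proves the lemma in the setting of Theorem B.

Now let $F=\mathbb Q(\sqrt5)$ and $\phi=(1+\sqrt5)/2$. The narrow class number is $1$, so $M=\delta\mathcal O$ with $\delta$ totally positive. Then $A_k=\delta\phi^{2k}$, every $b_k$ equals $3$, and every $m_i$ equals $1$. Thus $S''$ is empty and $P_i=\{\nu_{i-1},\nu_i\}$, where
$$\nu_i=(\sqrt5\,\delta\,\phi^{2i+1})^{-1}.$$
Hence $N(\nu_i)N(M)=\frac15$. Since $112\pi^2/5<222$, the lemma follows. ∎

### 6.2. Comparison with logarithmic forms

Choose a basis of $M$ in which $B_i=(0,1)$ and $B_{i+1}=(m,1)$, where $m=m_i$. In the dual basis, put
$$u=q^{(1,0)},\qquad v=q^{(-1,m)},\qquad t=q^{(0,1)}=q^{\nu_i}.$$
The toric chart at $p_i$ is $\{uv=t^m\}$. So $p_i$ is an $A_{m-1}$ point, smooth if $m=1$. The form $t\omega$ generates $K_Z$ there.

The sections $t\,dz_j\otimes\omega$ form a frame of $E$ over the preimage of this chart. Hence $\bar E=\rho_*E$ is locally free and $E=\rho^*\bar E$. Since $Z$ has rational singularities, Proposition 5.3 gives
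$$H^0(Z,\bar E)=H^0(Y,E),\qquad H^1(Z,\bar E)=0 .$$

There is a natural map $\Omega^1_Z\otimes K_Z\to\bar E$. Its kernel has finite support, so it does not affect $H^1$. Let $Q$ be its cokernel. To prove (5), it suffices to show that
$$H^0(Z,\bar E)\longrightarrow H^0(Z,Q)\quad\text{is surjective.} \tag{6}$$

Let $\mathcal R$ be the direct sum, over the boundary curves of $Z$, of the pullbacks of $K_Z$ to their normalisations. We regard $\mathcal R$ as a sheaf on $Z$. Taking residues in the $1$-form factor gives a map $\bar E\to\mathcal R$, which factors through $Q$. Define $Q_0$ by the exact sequence
$$0\to Q_0\to Q\to\mathcal R. \tag{7}$$

**Lemma 6.3.** *The sheaf $Q_0$ is supported at the singular points of $Z$. Its stalk at $p_i$ is*
$$\bigoplus_{l=2}^{m_i}q^{l\nu_i}\,\big(\Theta/\mathbb C\,d\log q^{\nu_i}\big)\otimes\omega .$$
*A section of $\bar E$ with zero residues maps to the classes of its Fourier coefficients with exponents $l\nu_i$.*

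*Proof.* At smooth points, $Q_0$ vanishes by the usual residue sequence.

At $p_i$, trivialise $K_Z$ by $t\omega$. Then $\bar E$ becomes $\mathcal O_Z\otimes\Theta$. The image $I$ of $\Omega^1_Z$ is generated by
$$u\,d\log u,\qquad v\,d\log v,\qquad t\,d\log t .$$
Any two of $d\log u$, $d\log v$, $d\log t$ form a basis of $\Theta$.

Let $J$ be the kernel of the residues along the two branches of $\{t=0\}$. Both $I$ and $J$ are graded by monomials, and their graded pieces are as follows.

| Monomial | Piece of $I$ | Piece of $J$ |
|---|---|---|
| $1$ | $0$ | $0$ |
| $u^a$, $a\ge1$ | $\mathbb C\,d\log u$ | $\mathbb C\,d\log u$ |
| $v^a$, $a\ge1$ | $\mathbb C\,d\log v$ | $\mathbb C\,d\log v$ |
| $u^at^b$ or $v^at^b$, $a,b\ge1$ | $\Theta$ | $\Theta$ |
| $t^b$, $1\le b<m$ | $\mathbb C\,d\log t$ | $\Theta$ |
| $t^b$, $b\ge m$ | $\Theta$ | $\Theta$ |

Thus $J/I=\bigoplus_{b=1}^{m-1}t^b(\Theta/\mathbb C\,d\log t)$. This module has finite length, so it is unchanged on passing to convergent series. Multiplying by $t\omega$ gives the statement. ∎

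### 6.3. Proof of (6)

**Step 1: all residues can be prescribed.** In the chart at $p_i$, the sheaf $K_Z$ is spanned by the $q^\mu\omega$ with $\langle\mu,B_i\rangle\ge1$ and $\langle\mu,B_{i+1}\rangle\ge1$. The charts at $p_{i-1}$ and $p_i$ cover $C_i$. It follows that $H^0(C_i,K_Z|_{C_i})$ has the basis $q^\mu\omega$, $\mu\in P_i$.

At each cusp, a section of $\mathcal R$ therefore lifts to a $V$-invariant family
$$r_i=\sum_{\mu\in P_i}r_{i,\mu}\,q^\mu\omega\qquad(i\in\mathbb Z).$$
For $\theta=\theta_1dz_1+\theta_2dz_2\in\Theta$, write $\theta(B)=\theta_1B^{(1)}+\theta_2B^{(2)}$. By (1), the residue of $s\in H^0(Z,\bar E)$ along $C_i$ is
$$\frac1{2\pi\sqrt{-1}}\sum_{\mu\in P_i}c_{\kappa,\mu}(s)(B_i)\,q^\mu\omega .$$
So for each $\mu\in S'$ we must solve
$$c_{\kappa,\mu}(s)(B_i)=2\pi\sqrt{-1}\;r_{i,\mu}\qquad\text{for all $i$ with }\mu\in P_i. \tag{8}$$

If $\mu\in P_i$, then $\mu$ attains its minimum on the convex hull of $M_+$ at the vertex $B_i$. This happens for at most two vertices, and two distinct vertices are linearly independent. Hence (8) has a solution in the two-dimensional space $\Theta$.

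By $V$-invariance, it is enough to impose (8) for one $\mu$ in each orbit. Lemma 6.2 and Proposition 5.4 provide a section $s$ that does so at all cusps. Thus $H^0(\bar E)\to H^0(\mathcal R)$ is surjective.

**Step 2: every section of $Q_0$ is attained.** Apply Proposition 5.4 to orbit representatives of $S'\cup S''$ at all cusps. Prescribe the coefficient $0$ on $S'$, and arbitrary coefficients on the representatives of $S''$. The resulting sections have zero residues. By Lemma 6.3, their images exhaust $H^0(Q_0)$.

Now take any section of $Q$. By Step 1, we may subtract the image of a section of $\bar E$ with the same residues. By (7), the difference lies in $H^0(Q_0)$, and Step 2 applies. This proves (6), and hence (5) and Proposition 6.1. ∎

## 7. Proofs of the main results

### Proof of Theorem A

Every $b_k$ equals $3$. So Proposition 4.1 shows that $Y=Z$ and that $K_Y$ is ample. Propositions 3.1 and 6.1 give $\pi_1(Y)=1$ and $H^1(Y,T_Y)=0$.

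For the invariants we use the standard formulas [vdG, Ch. IV]
$$e(X)=2\zeta_F(-1)\,d=\frac d{15},\qquad (K_Y+D)^2=2e(X).$$
Put $\ell=[(\mathcal O^\times)^2:V]$. There are $d/(\ell N(\mathfrak n))$ cusps, each resolved by a cycle of $\ell$ curves. So $D$ has $r=d/N(\mathfrak n)$ components, with $D^2=-r$ and $e(D)=r$. Hence
$$K_Y^2=\frac{2d}{15}-r,\qquad e(Y)=\frac d{15}+r.$$
Noether's formula gives $\chi(\mathcal O_Y)=d/60$. ∎

*Remark.* We have not optimised the constants, but some lower bound on the level is necessary. The same formulas hold whenever $N(\mathfrak n)\ge5$, and they give
$$\dim\operatorname{Def}(Y)\ge10\chi(\mathcal O_Y)-2K_Y^2=d\Big(\frac2{N(\mathfrak n)}-\frac1{10}\Big).$$
So for $F=\mathbb Q(\sqrt5)$ and $5\le N(\mathfrak n)<20$, the surface is not rigid.

### Proof of Theorem B

By Propositions 3.1 and 4.1, $Y$ is simply connected and minimal of general type. By §6.2, the singularities of $Z$ are of type $A$. By Proposition 6.1, $\operatorname{Def}(Z)$ is a reduced point.

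We use the theorem of Burns and Wahl [BW]; see also [Ca]. For a minimal surface of general type $Y$ with canonical model $Z$, it states that
$$\operatorname{Def}(Y)\cong\operatorname{Def}(Z)\times_{\prod_p\mathfrak h_p/\mathsf W_p}\prod_p\mathfrak h_p .$$
Here $p$ runs over the singular points of $Z$. The space $\mathfrak h_p$ is the reflection representation of the corresponding Weyl group $\mathsf W_p$, and $\mathfrak h_p/\mathsf W_p$ is the base of the semiuniversal deformation of $(Z,p)$.

In our case, $\operatorname{Def}(Y)$ is therefore the product of the scheme-theoretic fibres over $0$ of the maps $\mathfrak h_p\to\mathfrak h_p/\mathsf W_p$. For $A_{m-1}$ this fibre is
$$\operatorname{Spec}\mathbb C[t_1,\dots,t_m]/(e_1,\dots,e_m),$$
a point of length $m!$ and embedding dimension $m-1$. This proves the formula for $\operatorname{Def}(Y)$, and hence rigidity.

Finally, let $n>1$ be squarefree with $n\equiv2$ or $3\bmod4$. Take $F=\mathbb Q(\sqrt n)$ and $\mathfrak n=(34\sqrt n)$, which has norm $1156n$. At the cusp $\infty$,
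$$M=\{34(an+b\sqrt n):a,b\in\mathbb Z\}.$$
Totally positive elements have $a\ge1$. Those with $a=1$ are exactly those with $|b|\le\lfloor\sqrt n\rfloor$. So the convex hull has an edge of lattice length $2\lfloor\sqrt n\rfloor$, which is unbounded as $n$ varies. ∎

### Proof of Corollary C

(1) A finite subgroup of $\mathrm{SL}_2(\mathbb C)$ can be realised over a number field. By reduction at primes of degree one, it embeds in $\mathrm{SL}_2(\mathbb F_p)$ for infinitely many $p$.

Take $F=\mathbb Q(\sqrt5)$. A finite group $H\subset\mathrm{SL}_2(\mathbb C)^r$ then embeds in
$$\mathrm{SL}_2(\mathcal O/m)\cong\Gamma(15)/\Gamma(15m)$$
for some product $m$ of distinct primes not dividing $15|H|$. This quotient group acts on $Y(15m)$. We claim that $H$ acts freely.

Suppose the class of $\gamma\in\Gamma(15)$ lies in $H$ and has a fixed point. If the point lies in the open part, the class is trivial, because $\Gamma(15)$ is torsion-free.

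If the point lies on the boundary, multiply $\gamma$ by an element of $\Gamma(15m)$ so that it fixes a cusp $\kappa$ and a point of the infinite toric chain at $\kappa$. Then $\gamma$ acts by $z\mapsto\varepsilon^2z+b$ and preserves a nonzero cone of the fan. This forces $\varepsilon^2=1$. Since $\varepsilon\equiv1\bmod15$, we get $\varepsilon=1$, so $\gamma$ is unipotent. Its class then has order dividing $m$. As $m$ is prime to $|H|$, the class is trivial.

By Theorem A, the quotient $Y(15m)/H$ has fundamental group $H$ and ample canonical bundle. Its $H^1(T)$ is $H^1(Y(15m),T)^H=0$.

(2) Let $H$ be a nontrivial finite group. For each nontrivial cyclic subgroup $C\subset H$, the proof of (1) gives a surface $Y_C$ from Theorem A with a free $C$-action. Consider
$$\{f:H\to Y_C\ :\ f(cx)=cf(x)\text{ for all }c\in C\}\cong Y_C^{[H:C]}.$$
The group $H$ acts on it by $(gf)(x)=f(xg)$. A nontrivial $c\in C$ has no fixed point, since a fixed $f$ would satisfy $f(1)=f(c)=cf(1)$.

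So $H$ acts freely on the product of these manifolds over all $C$. The product is simply connected and has ample canonical bundle. Since $H^1(Y_C,T)=H^1(Y_C,\mathcal O)=0$, it is infinitesimally rigid by the Künneth formula. Its quotient by $H$ has the required properties.

(3) By the Aubin–Yau theorem, the surfaces of Theorem A carry Kähler–Einstein metrics of negative scalar curvature. For such a metric, Koiso [Ko] proved that the space of infinitesimal Einstein deformations has real dimension $2h^1(Y,T_Y)$. Here this is zero. ∎
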